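\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{qtn}{Question}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbf H_{\mathbb C}}
\newcommand{\al}{\alpha}
\newcommand{\gam}{\gamma}
\newcommand{\Gam}{\Gamma}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\sig}{\sigma}
\newcommand{\conj}{\overline}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
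\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}

\newenvironment{pf}{\begin{proof}}{\end{proof}}

\title{Cusps of nonarithmetic complex hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every nonuniform lattice in $\PU(n,1)$, $n \geq 2$, arithmetic or not, is virtually the monodromy group of a family of abelian varieties over its ball quotient. We deduce that its trace field is determined by any single loxodromic element whose axis does not lie over a compact geodesic subvariety, and that one cusped arithmetic geodesic submanifold forces the lattice to be arithmetic. We also extend the class number bound for cusps of Picard modular surfaces to a class of nonarithmetic surfaces.
\end{abstract}



\section{Introduction}\label{intro}


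A Picard modular group, by which we mean a nonuniform arithmetic lattice in $\PU(n,1)$, comes with a great deal of structure. Up to finite covers its quotient is a moduli space of abelian varieties, its parabolic fixed points are the isotropic lines over an imaginary quadratic field, and ideal classes distinguish its cusps. Stover \cite{Stover} counted the cusps of the maximal such lattices in $\PU(2,1)$, and showed that a bound on the number of cusps leaves finitely many arithmetic commensurability classes. The question in \cite{Stover} about one-cusped manifolds has since been answered by Deraux--Stover \cite{Deraux--Stover}. The remaining obstacle to classifying cusped complex hyperbolic orbifolds up to commensurability is the nonarithmetic lattices. This paper shows that the presence of a cusp forces much of the above structure on them as well.

Throughout, $n \geq 2$. The \emph{trace field} $k_\Delta$ of a subgroup $\Delta < \PU(n,1)$ is the field generated by the traces of its elements in the adjoint representation. Using work of Simpson \cite{Simpson} and Esnault--Groechenig \cite{Esnault--Groechenig}, Baldi--Ullmo \cite{Baldi--Ullmo} and Bader--Fisher--Miller--Stover \cite{BFMS} proved that every lattice has integral traces and a totally real trace field. Baldi and Ullmo also assembled the Galois conjugates of the lattice into an integral variation of Hodge structure. Their construction does not control the Hodge types, so it leaves open whether the variation comes from geometry, as Simpson's conjecture on rigid local systems predicts, and whether its period map lands in a Shimura variety. Both were known for the Deligne--Mostow lattices, by Cohen--Wolfart \cite{Cohen--Wolfart}, and geometric origin for compact surfaces follows from Langer--Simpson \cite{Langer--Simpson}. Our main result settles both points for all nonuniform lattices in all dimensions.


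\begin{thm}\label{intro abelian}
Let $\Gam < \PU(n,1)$ be a nonuniform lattice with trace field $k$. There are a totally imaginary quadratic extension $E$ of $k$ and a lift $\Gam_0 < \SU(n,1)$ of a finite index subgroup of $\Gam$ with the following properties.
\begin{enumerate}
\item The manifold $X = \Hy^n / \Gam_0$ carries a polarized abelian scheme of relative dimension $(n+1)[k : \Q]$ with an action of $\mc O_E$. Its monodromy is the direct sum of the Galois conjugates of $\Gam_0 \to \SU(n,1)$, and its classifying map is an immersion.
\item The abelian variety compactifying each cusp of $X$ has complex multiplication.
\end{enumerate}
\end{thm}


It follows that $X$ has only finitely many integral points, and that its CM points are Zariski dense only if $\Gam$ is arithmetic. See Corollary \ref{diophantine}. Our principal application is that very small subgroups of $\Gam$ already see the whole trace field.


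\begin{thm}\label{intro trace field}
Let $\Gam < \PU(n,1)$ be a nonuniform lattice and $\Delta < \Gam$ a subgroup containing a loxodromic element. Then either $k_\Delta = k_\Gam$, or the limit set of $\Delta$ lies in the ideal boundary of a complex totally geodesic subspace whose stabilizer in $\Gam$ acts on it cocompactly. In particular, $k_\Delta = k_\Gam$ if $\Delta$ is Zariski dense or also contains a parabolic element.
\end{thm}


\begin{cor}\label{intro arithmetic}
A nonuniform lattice $\Gam < \PU(n,1)$ is arithmetic as soon as one of the following holds.
\begin{enumerate}
\item Its intersection with some Picard modular group is Zariski dense.
\item The orbifold $\Hy^n / \Gam$ contains an immersed noncompact arithmetic totally geodesic suborbifold, real or complex, of real dimension at least two.
\item It contains vertical translations $T, T'$ with different fixed points such that $\tr(T T') \in \Q$, where $T$ and $T'$ are taken as unipotent matrices.
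\end{enumerate}
\end{cor}


The real hyperbolic analogues of (1) and (2) are false, because of the hybrids of Gromov and Piatetski-Shapiro \cite{GPS}. Part (1) says that a cusped nonarithmetic complex hyperbolic manifold cannot be built in that way, since it contains no Zariski dense piece of a Picard modular variety. Part (2) should be compared with the theorem of \cite{BFMS, Baldi--Ullmo} that \emph{infinitely many} maximal geodesic submanifolds force arithmeticity. Together with \cite[Corollary 1.2]{BFMS}, it shows that a nonarithmetic complex hyperbolic manifold has only finitely many noncompact geodesic submanifolds of real dimension at least two, maximal or not.

In outline, the Heisenberg lattice of a cusp acts on the limit mixed Hodge structure of each Galois conjugate, and Griffiths transversality then leaves room for only two Hodge types. The period map is therefore a holomorphic map to a bounded symmetric domain. A minimum principle shows that it strictly increases horospherical height at every cusp, and Ratner's theorem spreads this strictness over the manifold. The use of the Schwarz lemma to compare Galois conjugates is due, for Fuchsian groups with a modular embedding, to Schmutz Schaller--Wolfart \cite{Schmutz--Wolfart}. Theorem \ref{intro trace field} is an analogue of a theorem of Kenyon--Smillie on Veech groups \cite{Kenyon--Smillie}.

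Lastly, we return to counting cusps. Let $h_E$ be the class number of $E$ and $h_{E,3}$ the order of the $3$-torsion subgroup of its class group. The following adapts a descent argument of McMullen \cite{McMullen}, and the lower bound is the one found for arithmetic surfaces in \cite{Stover}.


\begin{thm}\label{intro count}
Suppose that $n = 2$ and that the field $k$ in Theorem \ref{intro abelian} is quadratic. Then every isotropic line defined over $E$ is either a parabolic fixed point of $\Gam$ or an ideal point of a lift of a compact complex geodesic curve in $\Hy^2 / \Gam$ with trace field $\Q$. If there is no such curve, then $\Hy^2 / \Gam$ has at least
\[
\frac{h_E}{h_{E,3}}
\]
cusps. Only finitely many fields $E$ arise from surfaces of this last kind with a given number of cusps.
\end{thm}


This bounds the fields and not the commensurability classes, and we do not decide whether there are infinitely many nonarithmetic classes. All of our arguments need a cusp, which leaves the following.


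\begin{qtn}
Does Theorem \ref{intro abelian}(1) hold for all uniform lattices in $\PU(n,1)$?
\end{qtn}


We fix notation in $\S$\ref{prelims} and state the results that we quote on Galois conjugates in $\S$\ref{conjugates}. The three theorems are proved in $\S$\ref{cusps}, $\S$\ref{trace fields} and $\S$\ref{counting}, respectively.


\section{Preliminaries}\label{prelims}



\subsection{Complex hyperbolic geometry}\label{geometry}


Let $V$ be a complex vector space with a hermitian form $\langle\, ,\rangle$ of signature $(n,1)$, linear in the first variable. Then $\Hy^n$ is the space of negative lines in $V$, with the metric of holomorphic curvature $-1$. Two distinct points of $\Hy^n$ or of its ideal boundary span a unique \emph{complex geodesic}, that is, a totally geodesic copy of $\Hy^1$. A loxodromic element of $\SU(n,1)$ with translation length $t$ has eigenvalues of modulus $e^{t/2}, e^{-t/2}, 1, \dots, 1$.

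Let $\Gam_0 < \SU(n,1)$ be a neat nonuniform lattice and $p$ a parabolic fixed point. Its stabilizer $\Gam_p$ is a lattice in the Heisenberg group of unipotent elements fixing $p$. Nontrivial central elements of a Heisenberg group are called \emph{vertical translations}. The center of $\Gam_p$ is generated by
\[
T = 1 + N, \qquad N = i \langle \,\cdot\, , u_p \rangle u_p,
\]
for some vector $u_p$ spanning $p$. Choose an isotropic $e_p$ with $\langle e_p, u_p \rangle = 1$, and identify $\{e_p, u_p\}^\perp$ with $\C^{n-1}$. The vectors $e_p + z + i \tau u_p$ identify $\Hy^n$ with the set of $w = (\tau, z)$ for which
\[
y(w) = \imag \tau - \tfrac{1}{2} |z|^2 > 0.
\]
The function $-\log y$ is a Busemann function for $p$, and the complex geodesics ending at $p$ are the half-planes on which $z$ is constant.

We have $T(\tau, z) = (\tau + 1, z)$, and each $\gam \in \Gam_p$ acts by
\begin{equation}\label{heisenberg}
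\gam(\tau, z) = (\tau + l(z), z + \lam)
\end{equation}
with $l$ a complex affine function. The \emph{translation parts} $\lam$ form a lattice $\Lam \subset \C^{n-1}$. The manifold $X = \Hy^n / \Gam_0$ is quasiprojective, and $A_p = \C^{n-1} / \Lam$ is the abelian variety added at $p$ in its toroidal compactification \cite{Mok}.


\subsection{Hermitian forms of arbitrary signature}\label{forms}


Let $W$ carry a nondegenerate indefinite hermitian form $(\, ,)$. The set $D$ of maximal negative definite subspaces of $W$ is a bounded symmetric domain, open in a Grassmannian. Give it the Kobayashi distance $d_D$, normalized to agree with the distance $d$ of $\S$\ref{geometry} on balls. Holomorphic maps do not increase these distances.

Fix a nonzero isotropic $u \in W$. For a subspace $F$ in the Grassmannian such that $F \not\subset u^\perp$ and $F \cap u^\perp$ is negative definite, define the \emph{height}
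\[
y_u(F) = \min \left\{ -\tfrac{1}{2} (v, v)\ :\ v \in F,\ (v, u) = 1 \right\}.
\]
This is a continuous function on an open set containing $D$, and it is positive on $D$. For $W = V$ and $u = u_p$ it is the function $y$ above.


\begin{lem}\label{height lemma}
Let $N_u = i (\,\cdot\, , u) u$ and $F \in D$, and let $C_F$ be the involution equal to $-1$ on $F$ and to $1$ on $F^\perp$.
\begin{enumerate}
\item We have $\tr(C_F N_u) = i / y_u(F)$.
\item For $t \in \C$, the map $\exp(t N_u)$ adds $\imag t$ to $y_u$ wherever $y_u$ is defined. If $\imag t > -y_u(F)$, then $\exp(t N_u) F \in D$.
\item The function $y_u$ is plurisuperharmonic on $D$.
\item There is a holomorphic map $\pi$ from $D$ to a ball, depending on $F$ and $u$, such that for all $F' \in D$,
\[
\log y_u(F') - \log y_u(F) \leq d(\pi F, \pi F') \leq d_D(F, F').
\]
\end{enumerate}
\end{lem}


\begin{pf}
Write $u = u_- + u_+$ with $u_- \in F$ and $u_+ \in F^\perp$, and set $r = (u_+, u_+) = -(u_-, u_-) > 0$. By the Cauchy--Schwarz inequality in $F$, the minimum defining $y_u(F)$ is attained at $v_0 = -u_- / r$ and equals $1 / 2r$. Since $\tr(C_F N_u) = i (C_F u, u) = 2 r i$, this gives (1).

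The map $\exp(t N_u)$ fixes $u^\perp$ pointwise. If $(v, u) = 1$, it sends $v$ to $v + i t u$, which lowers $(v, v)$ by $2 \imag t$. Both $v_0$ and $u$ are orthogonal to $F \cap u^\perp$, so (2) follows.

The subspace $U = F^\perp \oplus \C u_-$ contains $u$ and has negative index one. Every $F' \in D$ meets $U$ nontrivially by a dimension count, hence in exactly a line. So $\pi F' = F' \cap U$ defines a holomorphic map from $D$ to the ball of negative lines in $U$. By definition $y_u \circ \pi \geq y_u$, with equality at $F$ because $v_0 \in U$. On a ball, $y_u = \imag \tau - \frac{1}{2} |z|^2$ is plurisuperharmonic and $\log y_u$ is $1$-Lipschitz. The second fact gives (4). The first shows that at each point of $D$ the continuous function $y_u$ is touched from above by a plurisuperharmonic function, which gives (3).
\end{pf}



\section{Galois conjugates of a lattice}\label{conjugates}


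From now on, $\Gam < \PU(n,1)$ is a nonuniform lattice and $k = k_\Gam$. This field does not change on passing to a subgroup of finite index. Nothing in this section is new.


\subsection{Fields of definition}\label{fields}


\begin{thm}[{\cite[Theorem 1.3.1]{Baldi--Ullmo}, \cite[Theorem 1.5]{BFMS}}]\label{integrality}
The field $k$ is a totally real number field. There are a totally imaginary quadratic extension $E \subset \C$ of $k$ and a hermitian space $(V_E, h)$ over $E$, with complexification $V$, such that every element of $\Gam$ is represented by a similitude of $V_E$. A finite index subgroup of $\Gam$ lifts to a group $\Gam_0 < \SU(V_E)$ that preserves an $\mc O_E$-lattice $\mc L \subset V_E$.
\end{thm}


For a general lattice these references give a unitary group over a central division algebra over $E$. In our case the group contains an element $T$ with $T - 1$ of rank one on $V$, so the division algebra is $E$. Note that if $k = \Q$, then $\Gam_0$ has finite index in the lattice $\SU(\mc L)$, so $\Gam$ is arithmetic.

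We take $\Gam_0$ to be neat and to act trivially on $\mc L / 3 \mc L$, and we put $X = \Hy^n / \Gam_0$. For an embedding $\sig : E \to \C$, let $W_\sig = V_E \otimes_\sig \C$ with the hermitian form $h^\sig$. We write $\gam^\sig$ and $v^\sig$ for the images of endomorphisms and vectors of $V_E$. By Borel's density theorem $\Gam_0$ is Zariski dense in $\SL(V)$, and so $\Gam_0^\sig$ is Zariski dense in $\SL(W_\sig)$.


\subsection{Variations of Hodge structure}\label{variations}


Each $W_\sig$ underlies a polarized complex variation of Hodge structure on $X$. This means that there is a $\Gam_0$-equivariant holomorphic family of decreasing filtrations $F^j(w) \subset W_\sig$, $w \in \Hy^n$, such that
\begin{itemize}
\item derivatives of holomorphic sections of $F^j$ lie in $F^{j-1}$ (transversality), and
\item for one choice of sign, $\pm (-1)^j h^\sig$ is positive definite on $F^j \cap (F^{j+1})^\perp$ for all $j$.
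\end{itemize}
Indeed, $H^1(\Gam_0, \mf{sl}(V)) = 0$ by Garland--Raghunathan \cite{Garland--Raghunathan}, so $H^1(\Gam_0, \mf{sl}(W_\sig)) = 0$ and $W_\sig$ is rigid. By Mochizuki \cite[Theorem 10.5]{Mochizuki}, every representation of the fundamental group of a smooth quasiprojective variety deforms to one that underlies a variation. See \cite[$\S$4.2]{Baldi--Ullmo}. For the identity embedding we use the tautological variation, given by the negative line $w$ itself. The indices $j$ may be shifted by any integer.

Following \cite[Theorem 5]{Simpson}, choose such a variation for one $\sig$ in each conjugate pair, and give $W_{\conj \sig} = \conj{W}_\sig$ the conjugate variation, with degree $j$ replaced by $1 - j$. This makes $\mc L$ an integral variation of weight one, whose Hodge types $(j, 1-j)$ are so far unrestricted. The ring $\mc O_E$ acts on it, and it is polarized by $\mathrm{Tr}_{E / \Q}(\theta h)$, where $\theta = -\conj \theta \in E$ is chosen so that the numbers $\imag \sig(\theta)$ have the appropriate signs.

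Schmid's theorems therefore apply to $\mc L$, and hence to each summand $W_\sig$. In the coordinates of $\S$\ref{geometry}, with $q = e^{2 \pi i \tau}$, they say the following.


\begin{thm}[{\cite[Theorems 4.12 and 6.16]{Schmid}}]\label{schmid}
The map
\[
\Psi^\bullet(q, z) = \exp(-\tau N^\sig) F^\bullet(\tau, z)
\]
to the flag variety extends holomorphically across $q = 0$. For each $z$, the limit filtration $F_z^\bullet = \Psi^\bullet(0, z)$ induces on $\ker N^\sig / \operatorname{im} N^\sig$ a Hodge structure polarized by the induced hermitian form. Moreover, the isomorphism $N^\sig : W_\sig / \ker N^\sig \to \operatorname{im} N^\sig$ carries the image of $F_z^j$ onto $F_z^{j-1} \cap \operatorname{im} N^\sig$.
\end{thm}



\section{Hodge theory at a cusp}\label{cusps}



\subsection{The limit filtration}\label{limit}


Fix a parabolic fixed point $p$ and an embedding $\sig$. Write $W = W_\sig$, and let $(\, ,)$ be $\pm h^\sig$, with the sign to be chosen below. The operator $N^\sig$ is skew-adjoint, of rank one and square zero. Its image is thus an isotropic line $\C u$ and its kernel is $u^\perp$. Choose an isotropic $e$ with $(e, u) = 1$, and write
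\[
W = \C e \oplus W_0 \oplus \C u, \qquad W_0 = \{e, u\}^\perp \cong u^\perp / \C u.
\]
If $\gam \in \Gam_p$ has translation part $\lam$, then $\gam^\sig$ is unitary and acts trivially on the graded pieces of $\C u \subset u^\perp \subset W$. Hence
\[
\gam^\sig e \equiv e + \al(\lam) \pmod{\C u}, \qquad \gam^\sig m = m - (m, \al(\lam)) u \quad (m \in W_0),
\]
for a homomorphism $\al : \Lam \to W_0$. The images of the maps $\gam - 1$, $\gam \in \Gam_p$, span $p^\perp / p$. This is a statement of linear algebra over $E$, so it is preserved by $\sig$. In other words,
\begin{equation}\label{span}
\al(\Lam) \text{ spans } W_0 \text{ over } \C.
\end{equation}
The filtrations $F_z^\bullet$ satisfy transversality in $z$, by continuity. By \eqref{heisenberg} and equivariance, they also satisfy
\begin{equation}\label{equivariance}
F_{z + \lam}^\bullet = \exp(-l(z) N^\sig)\, \gam^\sig F_z^\bullet.
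\end{equation}


\begin{prop}\label{two types}
There is an integer $a$ such that $F^{a-1}(w) = W$ and $F^{a+1}(w) = 0$ for all $w \in \Hy^n$.
\end{prop}


\begin{pf}
The subspaces $F^j(w)$ and $F_z^j$ have the same dimension, so we may work with the limit filtration. Let $a$ be the largest $j$ for which $F_z^j \not\subset u^\perp$. By Theorem \ref{schmid}, $a - 1$ is the largest $j$ for which $u \in F_z^j$. The first description makes $a$ lower semicontinuous in $z$ and the second makes it upper semicontinuous, so it is constant.

It follows that the images $G^j \subset W_0$ of the subspaces $F_z^j \cap u^\perp$ have constant dimension. They form a polarized variation of Hodge structure over $\C^{n-1}$, which is $\Lam$-periodic by \eqref{equivariance}. This is a variation with trivial monodromy on the compact torus $A_p$. By the theorem of the fixed part \cite[Theorem 7.22]{Schmid}, the $G^j$ do not depend on $z$.

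Locally in $z$, choose a holomorphic section $v(z)$ of $F_z^a$ with $(v, u) = 1$, and write $v(z) \equiv e + x(z) \pmod{\C u}$ with $x(z) \in W_0$. The class of $x(z)$ modulo $G^a$ is independent of the choice, and \eqref{equivariance} gives
\begin{equation}\label{x law}
x(z + \lam) \equiv x(z) + \al(\lam) \pmod{G^a}.
\end{equation}
The derivatives of $v$ lie in $F_z^{a-1} \cap u^\perp$, so $x$ is constant modulo $G^{a-1}$. Thus $\al(\Lam) \subset G^{a-1}$, and $G^{a-1} = W_0$ by \eqref{span}. As $F_z^{a-1}$ also contains $u$ and $v(z)$, it equals $W$.

Since $u \notin F_z^a$, for each $m \in G^a$ there is a unique number $b_z(m)$ with $m + b_z(m) u \in F_z^a$. It is linear in $m$ and holomorphic in $z$, and \eqref{equivariance} gives
\begin{equation}\label{b law}
b_{z + \lam}(m) = b_z(m) - (m, \al(\lam)).
\end{equation}
Suppose that $m \in G^{a+1}$. Then $m + b_z(m) u$ is a section of $F_z^{a+1}$. Its derivatives are multiples of $u$ lying in $F_z^a$, so they vanish. By \eqref{b law}, $m$ is orthogonal to $\al(\Lam)$, and so $m = 0$ by \eqref{span}. Since $F_z^{a+1}$ lies in $u^\perp$ and does not contain $u$, it is zero.
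\end{pf}


Now fix the sign of $(\, ,)$ so that $F^a(w)$ is negative definite, and let $D_\sig$ be the domain of $\S$\ref{forms}. The proposition gives an equivariant holomorphic map
\[
f_\sig : \Hy^n \to D_\sig, \qquad f_\sig(w) = F^a(w),
\]
which does not depend on the cusp that we used.


\begin{lem}\label{normal form}
There is an orthogonal decomposition $W_0 = W^+ \oplus W^-$ into positive and negative definite subspaces such that $F_z^a$ is spanned by
\[
e + x(z) + i \beta(z) u \qquad \text{and} \qquad m + b_z(m) u \quad (m \in W^-).
\]
Here $\beta$ is holomorphic, and $x(z) \in W^+$ and $b_z \in (W^-)^*$ are complex affine in $z$. The components $\al^+$ and $\al^-$ of $\al$ extend to a linear and an antilinear map on $\C^{n-1}$, respectively.
\end{lem}


\begin{pf}
Put $W^- = G^a$. It is isometric to $F_z^a \cap u^\perp$, which is a limit of the negative subspaces $f_\sig(w) \cap u^\perp$, and it is nondegenerate by Theorem \ref{schmid}. So it is negative definite. Its dimension is $\dim F^a - 1$, the negative index of $W_0$, so its orthogonal complement $W^+$ is positive definite. There is now a unique choice of $v(z)$ with $x(z) \in W^+$, and \eqref{x law} becomes $x(z + \lam) = x(z) + \al^+(\lam)$. By this and \eqref{b law}, the derivatives of $x$ and $b$ are holomorphic and $\Lam$-periodic, hence constant. Thus $x$ and $b$ are affine, and $\al^+(\lam)$ and $(m, \al^-(\lam))$ are complex linear in $\lam$.
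\end{pf}



\subsection{Proof of the main result}\label{main proof}


\begin{proof}[Proof of Theorem \ref{intro abelian}]
Carry out the construction of $\S$\ref{variations} with the indices shifted so that $a = 1$ for each chosen $\sig$. By Proposition \ref{two types}, $\mc L$ is then a polarized integral variation with only the types $(1,0)$ and $(0,1)$. It is therefore the first cohomology of a family of polarized abelian varieties with an $\mc O_E$-action and a level $3$ structure. The family is algebraic by Borel's extension theorem \cite{Borel}. Its relative dimension is half the rank of $\mc L$, and its monodromy is $\bigoplus_\sig W_\sig$. One component of its period map is the identity of $\Hy^n$, so the classifying map is an immersion. This proves (1).

For (2), let $V_0$ be the $E$-vector space $p^\perp / p$. After multiplication by a complex scalar, $\Lam$ lies in $V_0$, and $\al$ is a scalar multiple of $\lam \mapsto \lam^\sig$. Since $\Lam$ is a lattice in $V_0 \otimes_k \R = \C^{n-1}$, we have $\Lam \otimes k = V_0$. Multiplication by an element $\theta = -\conj \theta \neq 0$ of $E$ is thus an operator
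\[
\Theta = \sum_j c_j \Theta_j, \qquad \Theta_j \in \End(\Lam \otimes \Q),
\]
where the $c_j$ are a basis of $k$ over $\Q$. The complex structure $J$ of $A_p$ is a real multiple of $\Theta$.

For each $\sig$, the map $\al$ extends to a real linear isomorphism $\Lam \otimes \R \to W_0$ that carries $\sum \sig(c_j) \Theta_j$ to multiplication by $\sig(\theta)$. By Lemma \ref{normal form}, it carries $J$ to multiplication by $i$ on $W^+$ and by $-i$ on $W^-$. These two operators commute. The matrix $(\sig(c_j))$, indexed by the embeddings of $k$, is invertible, so $\Theta$ commutes with every $\Theta_j$. Since the $c_j$ are independent over $\Q$, the $\Theta_j$ commute with each other. So $J$ is a real point of a commutative $\Q$-subalgebra of $\End(\Lam \otimes \Q)$. The Mumford--Tate group of $A_p$ is then commutative, which means that $A_p$ has complex multiplication.
\end{proof}


The first part of the next corollary is predicted by the Lang--Vojta conjecture. The second is of the Andr\'e--Oort type discussed in \cite{Baldi--Ullmo}.


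\begin{cor}\label{diophantine}
A separated model of $X$ of finite type over a finitely generated ring $R \subset \C$ has finitely many $R$-points. The points of $X$ whose fiber has complex multiplication are Zariski dense if and only if $\Gam$ is arithmetic.
\end{cor}


\begin{pf}
The classifying map from $X$ to the moduli space of polarized abelian varieties with level $3$ structure has finite fibers. It is defined over $R$ after we enlarge $R$, and the target has finitely many $R$-points by Faltings \cite{Faltings}.

CM points are dense in a Shimura variety, which gives one direction of the second claim. Conversely, if they are Zariski dense in $X$, then the closure of the image of $X$ is a special subvariety, by Tsimerman \cite{Tsimerman}. It is thus uniformized by an orbit of the generic Mumford--Tate group. That group contains the $\Q$-Zariski closure of the monodromy, which is $\mathrm{Res}_{k / \Q} \SU(V_E)$ because $k$ is the trace field. Hence $n \geq \sum \dim D_\sig$, where the sum is over the real places of $k$. The identity place contributes $n$, and every term is positive because every $W_\sig$ is isotropic. So $k = \Q$.
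\end{pf}



\subsection{Comparing heights}\label{comparing}


Keep the notation of $\S$\ref{limit}, and scale $u$ so that $N^\sig = \epsilon N_u$ with $\epsilon = \pm 1$. The following inequality drives the rest of the paper.


\begin{prop}\label{height gain}
We have $\epsilon = 1$. If $\sig$ is not the identity on $k$, then
\[
y_u(f_\sig(w)) > y(w) \qquad \text{for all } w \in \Hy^n.
\]
\end{prop}


\begin{pf}
By Lemma \ref{height lemma}(2),
\[
y_u(f_\sig(w)) = \epsilon \imag \tau + y_u(\Psi^a(q, z)).
\]
The last term extends continuously to $q = 0$, since $F_z^a$ lies in the domain of $y_u$ by Lemma \ref{normal form}. The left side is positive, so $\epsilon = 1$. Therefore
\[
\psi(q, z) = y_u(f_\sig(w)) - y(w) = y_u(\Psi^a(q, z)) + \tfrac{1}{2} |z|^2
\]
is, for fixed $z$, a continuous function on the disc $|q| < e^{-\pi |z|^2}$. As $y$ is harmonic in $\tau$, Lemma \ref{height lemma}(3) shows that $\psi$ is superharmonic away from $q = 0$. Being continuous there, it is superharmonic on the whole disc. Also $\psi > -y$, and $y$ tends to zero at the boundary. By the minimum principle, on each disc $\psi$ is either everywhere positive or identically zero.

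We claim that the central value $c(z) = \psi(0, z)$ does not depend on $z$. Write $|m|^2 = -(m, m)$ on $W^-$. By Lemma \ref{normal form},
\[
y_u(F_z^a) = \imag \beta(z) - \tfrac{1}{2} |x(z)|^2 + \min_{m \in W^-} \left( \tfrac{1}{2} |m|^2 - \real b_z(m) \right),
\]
so that
\[
c(z) = \imag \beta(z) + \tfrac{1}{2} \left( |z|^2 - |x(z)|^2 - |b_z|^2 \right).
\]
Since $x$ and $b$ are affine, the form $\partial \conj \partial c$ has constant coefficients. Both heights are $\Gam_p$-invariant, so $c$ is a function on the torus $A_p$. An exact form with constant coefficients on a torus is zero. Thus $c$ is pluriharmonic on $A_p$, and so it is constant.

If $c > 0$ we are done. Suppose instead that $c = 0$, so that $\psi$ vanishes identically. We must show that $\sig$ is the identity on $k$. By Lemma \ref{height lemma}(1) and equivariance,
\begin{equation}\label{trace identity}
\tr \left( C_{f_\sig(w)} (\gam N \gam^{-1})^\sig \right) = \tr \left( C_w\, \gam N \gam^{-1} \right)
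\end{equation}
for all $w \in \Hy^n$ and $\gam \in \Gam_0$. The elements $Z \in \mf{sl}(V)$ with $\tr(C_w Z) = 0$ for all $w$ form a proper $\SU(n,1)$-invariant complex subspace, which must be zero. By \eqref{trace identity}, every linear relation among the $(\gam N \gam^{-1})^\sig$ therefore holds among the $\gam N \gam^{-1}$. By Zariski density these two families span $\mf{sl}(W)$ and $\mf{sl}(V)$. We obtain a $\Gam_0$-equivariant linear surjection $\mf{sl}(W) \to \mf{sl}(V)$, which is an isomorphism by dimension. Hence $\sig(\tr \Ad \gam) = \tr \Ad \gam$ for all $\gam \in \Gam_0$, as required.
\end{pf}



\section{Trace fields and arithmeticity}\label{trace fields}



\subsection{Tight geodesics}\label{tight}


Fix $\sig$ that is not the identity on $k$, and write $f = f_\sig$ and $D = D_\sig$. Call a complex geodesic \emph{tight} if $f$ preserves distances on it. The set of tight geodesics is closed and $\Gam_0$-invariant.


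\begin{lem}\label{axis}
Let $\gam \in \Gam_0$ be loxodromic with translation length $t$. If $\gam^\sig$ has an eigenvalue of modulus $e^{t/2}$, then the complex geodesic $H$ containing the axis of $\gam$ is tight.
\end{lem}


\begin{pf}
A corresponding eigenvector $v$ is isotropic, and $y_v(f(\gam w)) = e^t y_v(f(w))$ for all $w$. Take $w$ on the axis, and apply Lemma \ref{height lemma}(4) to $v$ and $F = f(w)$. We get a holomorphic map $\pi$ from $D$ to a ball with
\[
d(\pi f(w), \pi f(\gam w)) \geq t = d(w, \gam w).
\]
Compose $\pi f|_H$ with the orthogonal projection onto the complex geodesic through these two image points. By the equality case of the Schwarz--Pick lemma, the composition is an isometry. None of the three maps increases distances, so $f|_H$ preserves them.
\end{pf}


\begin{lem}\label{vertical}
No complex geodesic ending at a parabolic fixed point is tight.
\end{lem}


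\begin{pf}
Use the notation of $\S$\ref{comparing} at that fixed point. If $w$ lies on the geodesic, then so does $T w$. Let $\delta(s)$ be the distance from $i s$ to $1 + i s$ in the upper half-plane. This is a strictly decreasing function, and $d(w, T w) = \delta(y(w))$. By Lemma \ref{height lemma}(2), $t \mapsto \exp(t N^\sig) f(w)$ maps the half-plane $\imag t > -y_u(f(w))$ holomorphically into $D$. It sends $0$ and $1$ to $f(w)$ and $f(T w)$. By Proposition \ref{height gain},
\[
d_D(f(w), f(T w)) \leq \delta(y_u(f(w))) < \delta(y(w)) = d(w, T w). \qedhere
\]
\end{pf}


Call a complex totally geodesic subspace of positive dimension \emph{cocompact} if its stabilizer in $\Gam$ acts on it cocompactly. Such a subspace is proper, and its ideal boundary contains no parabolic fixed point, since a geodesic ray ending at such a point leaves every compact subset of $X$. There are countably many cocompact subspaces, because each is spanned by finitely many loxodromic fixed points.


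\begin{prop}\label{tight is compact}
Every tight geodesic $H$ lies in a cocompact subspace.
\end{prop}


\begin{pf}
Let $S \cong \SU(1,1)$ be the standard subgroup of $\SU(n,1)$ acting on $H$. By Ratner's theorem \cite{Ratner}, the closure of $\Gam_0 S$ is $\Gam_0 S'$, where $S' \supset S$ is a closed connected subgroup in which $\Gam_0 \cap S'$ is a lattice. Any such $S'$ is a compact extension of a conjugate of a standard $\SU(m,1)$ or $\SO_0(m,1)$, and it preserves the associated totally geodesic subspace $Y \supset H$ \cite[$\S$2.1]{BFMS}. Since $Y$ contains a complex geodesic, we are in the first case. Thus $S'$ is transitive on the complex geodesics of $Y$. Each of them is a limit of $\Gam_0$-translates of $H$, so all of them are tight.

The group $\Gam_0 \cap S'$ acts on $Y$ with finite covolume. If the action were not cocompact, there would be a parabolic fixed point in the ideal boundary of $Y$, and a complex geodesic of $Y$ ending at it. This contradicts Lemma \ref{vertical}.
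\end{pf}



\subsection{Subgroups with smaller trace field}\label{subgroups}


\begin{proof}[Proof of Theorem \ref{intro trace field}]
Suppose that $k_\Delta \neq k$, and choose $\sig : E \to \C$ that is the identity on $k_\Delta$ but not on $k$. Every loxodromic element of $\Delta$ has a power that lifts to some $\gam \in \Gam_0$, of translation length $t$, say. All powers of $\Ad \gam^\sig$ and $\Ad \gam$ have the same traces, so both have spectral radius $e^t$. The moduli of the eigenvalues of $\gam^\sig$ are symmetric under inversion, since $\gam^\sig$ preserves a hermitian form. The largest is therefore $e^{t/2}$. By Lemma \ref{axis}, the fixed points of every loxodromic element of $\Delta$ span a tight geodesic.

Let $\Omega$ be the limit set of $\Delta$. If $\Delta$ is elementary, then $\Omega$ is one such pair of points and Proposition \ref{tight is compact} finishes the proof. Otherwise $\Omega$ is perfect and these pairs are dense in $\Omega \times \Omega$, so any two distinct points of $\Omega$ span a tight geodesic. By Proposition \ref{tight is compact}, $\Omega$ is covered by the boundaries of the countably many cocompact subspaces. By Baire's theorem, the boundary of one of them, $Y$, contains a nonempty open subset $O$ of $\Omega$.

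Take a loxodromic $g \in \Delta$ with attracting fixed point in $O$. Choose a finite subset of $\Omega$ that avoids the repelling fixed point and has the same linear span in $V$ as $\Omega$. A large power of $g$ moves this subset into $O$ and preserves that span. So $O$ and $\Omega$ have the same span, and $\Omega$ lies in the boundary of $Y$.

This cannot happen if $\Delta$ is Zariski dense, because then $\Omega$ spans $V$. Nor can it happen if $\Delta$ contains a parabolic element, whose fixed point lies in $\Omega$.
\end{proof}


\begin{proof}[Proof of Corollary \ref{intro arithmetic}]
It suffices to show that $k = \Q$. By Theorem \ref{intro trace field}, we need only find $\Delta < \Gam$ with $k_\Delta = \Q$ that is either Zariski dense or generated by two parabolic elements with different fixed points. Recall that $\tr \Ad \gam = |\tr \gam|^2 - 1$ for $\gam \in \SU(n,1)$.

In case (1), take $\Delta$ to be the intersection, since Picard modular groups have trace field $\Q$.

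In case (2), the stabilizer of a lift of the suborbifold is a compact extension of $\SU(m,1)$ or $\SO_0(m,1)$. Choose two parabolic elements of $\Gam$ in this stabilizer with different fixed points. Suitable powers are unipotent, and so lie in the noncompact factor. A nonuniform arithmetic lattice in that factor is commensurable with the integral points of a hermitian form over an imaginary quadratic field, or of a quadratic form over $\Q$ \cite{Morris}. Further powers thus generate a group $\Delta$ whose traces on $V$ lie in an imaginary quadratic field or in $\Q$. Then $k_\Delta = \Q$.

In case (3), let $\Delta = \langle T, T' \rangle$. It acts trivially on the orthogonal complement of the two fixed points. On their span, in a suitable basis, the generators act by
\[
\begin{pmatrix} 1 & 1 \\ 0 & 1 \end{pmatrix}, \qquad \begin{pmatrix} 1 & 0 \\ s & 1 \end{pmatrix}, \qquad s = \tr(T T') - n - 1.
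\]
All traces in $\Delta$ are therefore rational.
\end{proof}


\begin{rem}
The second alternative in Theorem \ref{intro trace field} cannot be dropped. The Deligne--Mostow lattice \cite{Deligne--Mostow} with weights $\frac{1}{12}(3,3,5,6,7)$ is nonuniform and has trace field $\Q(\sqrt 3)$. The curve on which the points of weights $\frac{5}{12}$ and $\frac{6}{12}$ collide is uniformized by the cocompact triangle group $(2,6,6)$. The commutator subgroup of its stabilizer has trace field $\Q$.
\end{rem}



\section{Counting cusps}\label{counting}


This section proves Theorem \ref{intro count}. Assume that $n = 2$ and that $k$ is quadratic. Let $\sig$ be an embedding of $E$ that is nontrivial on $k$, and put $f = f_\sig$. Here $D_\sig$ is again a complex hyperbolic plane.


\subsection{The cusp set}\label{cusp set}


The height used below is modeled on the one in \cite{McMullen}.


\begin{prop}\label{dichotomy}
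An isotropic line $\ell \subset V_E$ is either a parabolic fixed point of $\Gam$ or an ideal point of a cocompact complex geodesic whose Fuchsian group has trace field $\Q$.
\end{prop}


\begin{pf}
Let $v$ span $\ell$, let $I_v = \{ c \in E : c v \in \mc L \}$, and define
\[
\mathrm{ht}_w(\ell) = \frac{\mathrm{N}_{E / \Q}(I_v)}{y_v(w)\, y_{v^\sig}(f(w))}.
\]
This does not depend on $v$, because $\mathrm{N}_{E / \Q}(c) = |c|^2 |\sig(c)|^2$. It is unchanged when an element of $\Gam_0$ acts on both $w$ and $\ell$. By Lemma \ref{height lemma}(1), $1 / y_v(w)$ and $1 / y_{v^\sig}(f(w))$ are the values at $v$ and $v^\sig$ of positive definite hermitian forms that depend continuously on $w$. So $\mathrm{ht}_w$ is a Weil height, and by Northcott's theorem only finitely many lines have bounded height as $w$ ranges over a compact set.

Let $w_t$ be a unit speed geodesic ray ending at $\ell$. Then $y_v(w_t) = e^t y_v(w_0)$, while $y_{v^\sig}(f(w_t)) \geq e^{-t} y_{v^\sig}(f(w_0))$ by Lemma \ref{height lemma}(4). Hence $\mathrm{ht}_{w_t}(\ell)$ is bounded. Suppose that $\ell$ is not a parabolic fixed point. Then there are $t_j \to \infty$ and distinct $\gam_j \in \Gam_0$ such that $\gam_j w_{t_j}$ stays in a compact set. The lines $\gam_j \ell$ take finitely many values, so a nontrivial $\gam \in \Gam_0$ fixes $\ell$, and $\gam$ must be loxodromic. Its eigenvalue $\kappa$ on $\ell$ is a unit of $\mc O_E$, so $|\sig(\kappa)| = |\kappa|^{-1}$. By Lemma \ref{axis} and Proposition \ref{tight is compact}, the complex geodesic $H$ containing its axis is tight and cocompact.

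This geodesic comes from the plane $U \subset V_E$ spanned by the eigenlines for $\kappa$ and $1 / \conj \kappa$. If $g \in \Gam_0$ preserves $H$ and has translation length $t > 0$, then
\[
\frac{(\tr g|_U)^2}{\det g|_U} = 4 \cosh^2 (t / 2).
\]
Since $H$ is tight, $g^\sig$ also has translation length $t$. Its eigenvalue on the anisotropic line orthogonal to $U^\sig$ has modulus one, so the same formula holds for $g^\sig$ on $U^\sig$. Thus $4 \cosh^2 (t/2)$ is an element of $k$ fixed by $\sig$, and it is rational. These numbers generate the trace field of the Fuchsian group.
\end{pf}



\subsection{Ideal classes}\label{classes}


\begin{prop}\label{orbits}
The group $\Gam$ has at least $h_E / h_{E,3}$ orbits of isotropic lines in $V_E$.
\end{prop}


\begin{pf}
For a prime $\mf p$ of $E$ and a nonzero vector $v$, let $\mu_{\mf p}(v)$ be the largest $j$ with $v \in \mf p^j \mc L_{\mf p}$. If $g \in \GL(V_E)$ represents an element of $\Gam$, the integer $3 \mu_{\mf p}(g v) - \mathrm{ord}_{\mf p}(\det g)$ depends only on the coset of that element in $\Gam_0 \backslash \Gam$. Let $\nu_{\mf p}(v)$ be its minimum over the finitely many cosets. Then $\nu_{\mf p} = 3 \mu_{\mf p}$ for almost all $\mf p$. The fractional ideal $\mf b(v) = \prod \mf p^{\nu_{\mf p}(v)}$ satisfies
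\[
\mf b(c v) = c^3 \mf b(v), \qquad \mf b(g v) = \det(g)\, \mf b(v)
\]
for $c \in E^\times$ and $g$ as above. Its ideal class thus depends only on the $\Gam$-orbit of the line $E v$.

Fix an isotropic $v$ and extend it to a basis in which $h$ is antidiagonal. For a finite idele $c$ of $E$, the matrix $\mathrm{diag}(c, \conj c / c, 1 / \conj c)$ is a finite adelic point of $\SU(V_E)$ that sends $v$ to $c v$. By strong approximation it equals $g_1 g_2$, where $g_1$ lies in the open subgroup preserving every $\nu_{\mf p}$ and $g_2 \in \SU(V_E)$ is rational. Then $g_2 v$ is isotropic and $\mf b(g_2 v) = (c)^3 \mf b(v)$. So our invariant takes every value in a coset of the group of cubes $\Cl(E)^3$, which has order $h_E / h_{E,3}$.
\end{pf}


\begin{proof}[Proof of Theorem \ref{intro count}]
The first two claims follow from Propositions \ref{dichotomy} and \ref{orbits}. For the last, the ratio of two generators of $\Lam$ lies in $E$, as we saw in $\S$\ref{main proof}, and it is imaginary quadratic by Theorem \ref{intro abelian}(2). Hence $E$ is biquadratic, and it is generated by its two imaginary quadratic subfields.

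Let $K$ be either of them. By class field theory the norm map $\Cl(E) \to \Cl(K)$ has image of index at most two, so
\[
\frac{h_E}{h_{E,3}} \geq \frac{1}{2} \cdot \frac{h_K}{h_{K,3}}.
\]
As observed in \cite[$\S$4.4]{Stover}, Siegel's bound $h_K \gg |d_K|^{1/2 - \varepsilon}$ and the bound $h_{K,3} \ll |d_K|^{1/3 + \varepsilon}$ of Ellenberg--Venkatesh \cite{Ellenberg--Venkatesh} show that the right side tends to infinity with the discriminant $|d_K|$. A bound on the number of cusps therefore leaves finitely many possibilities for both subfields, and so for $E$.
\end{proof}



\end{document}
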